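\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{{\mathbf x}}
\newcommand{\h}{{\mathbf h}}
\newcommand{\p}{{\mathbf p}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Fourier dimension of statistical equilibria]{Fourier dimension of the statistical equilibrium of stochastic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The statistical equilibrium of a stochastic flow is the random measure obtained by transporting a smooth mass from the remote past. For a chaotic flow it is the random counterpart of the SRB measure of a strange attractor. We prove that its Fourier transform almost surely has polynomial decay whenever a smooth vector field on the torus is perturbed by a smooth, homogeneous, non-degenerate noise and the top Lyapunov exponent is positive. No uniform hyperbolicity or conformality is assumed. The same holds for a family of smooth isotropic Brownian flows.

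\medskip
We also obtain an exact value. For isotropic Brownian flows in $\R^d$, $d\ge3$, whose velocity has regularity between $C^1$ and $C^2$ and whose compressibility $\wp$ is small, the Fourier dimension is almost surely $(d-4\wp)/(1+2\wp)$. It coincides with the correlation dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $U(t,x)$ be a centered Gaussian vector field on $\R^d$ which is a two-sided Brownian motion in $t$ and has spatial covariance
$$
\E[U(1,x)U(1,y)^T]=C(x-y),\qquad C(z)=\int e^{ik\cdot z}\,Q(dk).
$$
Here $Q$ is a finite even measure with values in the non-negative symmetric matrices. Given a vector field $b$, the equation
\begin{equation}\label{flow}
d\varphi_{s,t}(x)=b(\varphi_{s,t}(x))\,dt+U(dt,\varphi_{s,t}(x)),\qquad \varphi_{s,s}(x)=x,
\end{equation}
defines a stochastic flow of diffeomorphisms. If $m$ is an invariant measure for the motion of one point, the push-forwards $\varphi_{-T,0}m$ converge as $T\to\infty$ to a random measure $\mu$. It is called the {\it statistical equilibrium}, or the sample measure, of the flow.

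\medskip

The dimension theory of $\mu$ goes back to the 1980s. On a compact manifold, Le Jan \cite{LJ87} proved that $\mu$ is atomic if the top Lyapunov exponent $\lambda_{\rm top}$ is negative. If $\lambda_{\rm top}>0$, Ledrappier and Young \cite{LY1,LY2} proved that $\mu$ is an SRB measure and that, for non-degenerate noise, its Hausdorff dimension is given by the Kaplan--Yorke formula. In particular, $\mu$ is singular when volume is contracted on average. The motion of two points was studied by Baxendale and Stroock \cite{BS}, and for isotropic flows by Le Jan \cite{LJ85} and Baxendale and Harris \cite{BH}. In physics, $\mu$ describes the clustering of particles in a compressible random fluid, see Bec, Gaw\c{e}dzki and Horvai \cite{BGH}.

\medskip

These results describe the mass of small balls, and they do not give pointwise decay of the Fourier transform $\widehat\nu(\xi)=\int e^{-i\xi\cdot x}d\nu(x)$. For a locally finite measure $\mu$, we define the {\it Fourier dimension} by
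$$
\dim_F\mu=\sup\{s\in[0,d]:\ \widehat{\chi\mu}(\xi)=O(|\xi|^{-s/2})\ \mbox{for all }\chi\in C_c^\infty(\R^d)\}.
$$
Write $I_s(\nu)=\iint|x-y|^{-s}d\nu(x)d\nu(y)$. The {\it correlation dimension} $\dim_2\mu$ is the supremum of those $s<d$ for which $I_s(\mu|_B)<\infty$ for every ball $B$. The Fourier representation of the energy gives $\dim_F\mu\le\dim_2\mu$.

\medskip

Deciding when a measure produced by a non-linear dynamical system has positive Fourier dimension, and finding the value, are basic problems of the subject; see the survey of Sahlsten \cite{Sa}. Positivity is known for many conformal systems, for instance by the work of Jordan and Sahlsten \cite{JS} and of Bourgain and Dyatlov \cite{BD}. For non-conformal systems it is known under structural assumptions, such as uniform hyperbolicity with bunching (Leclerc \cite{Le}) or a product structure (Baker, Khalil and Sahlsten \cite{BKS}). The exact value is generally open. Recent lower and upper bounds are due to Lequen and Sahlsten \cite{LS} and to Fraser \cite{Fr}.

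\medskip

Exact values are available for several random measures which are built from independent pieces. Kahane \cite{Ka} treated Brownian images, and Fraser and Sahlsten \cite{FS} treated the Brownian graph. For Mandelbrot cascades and Gaussian multiplicative chaos on the line, the Fourier dimension equals the correlation dimension \cite{CLS,LQT}. The closest work to ours is that of Ekstr\"om \cite{Ek}. For a given set in $\R$, he constructed a random $C^\gamma$ diffeomorphism under which the image has Fourier dimension at least $1/\gamma$ times the Hausdorff dimension. As far as we know, it was not known whether the Fourier transform of a singular statistical equilibrium tends to zero.

\subsection{Main results.} We settle the positivity problem for the following two classes of random dynamical systems.

\begin{definition}\label{def}
The flow is {\it periodic} if $b$ is smooth and $2\pi\Z^d$-periodic and $Q=\sum_{k\in\Z^d}Q_k\delta_k$, where $Q_k$ decreases rapidly and is positive definite for $k\neq0$. It then acts on $\T^d=\R^d/2\pi\Z^d$. We take for $m$ the invariant probability of the one-point motion, lifted to $\R^d$.

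The flow is {\it isotropic} if $b=0$ and, for some $\e>0$ and some smooth radial function $g>0$,
\begin{equation}\label{spec}
Q(dk)=\big(|k|^2I-(1-\e)\,kk^T\big)\,g(k)\,dk.
\end{equation}
We take for $m$ the Lebesgue measure. We consider two cases. The flow is {\it smooth} if $g$ is a Schwartz function. It has {\it regularity} $\gamma\in(1,2)$ if
$$
g(k)\gtrsim(1+|k|)^{-d-2\gamma-2},\qquad|\partial^\alpha g(k)|\lesssim_\alpha(1+|k|)^{-d-2\gamma-2-|\alpha|}\quad\mbox{for all }\alpha .
$$
\end{definition}

The main example of regularity $\gamma$ is $g(k)=(1+|k|^2)^{-d/2-\gamma-1}$. For an isotropic flow we define the {\it compressibility} $\wp$ and the exponent $D$ by
$$
\wp=\frac{\E(\dv U)^2}{\E|\nabla U|^2}=\frac{\e}{d-1+\e},\qquad D=\frac{d-4\wp}{1+2\wp}.
$$
The condition $D>0$ is equivalent to $\lambda_{\rm top}>0$ \cite{LJ85,BH}.

\begin{theorem}\label{thmA}
Suppose that the flow is periodic with $\lambda_{\rm top}>0$, or smooth and isotropic with $D>0$. Then there is a constant $\kappa>0$ such that $\dim_F\mu\ge\kappa$ almost surely.
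\end{theorem}

In the periodic case the drift is arbitrary and the noise may be as weak as we like. By Le Jan's theorem, the conclusion is false when $\lambda_{\rm top}<0$.

\subsection{An exact result.} For flows of finite regularity the bound is explicit, and it is sharp for weak compressibility.

\begin{theorem}\label{thmB}
Suppose that the flow is isotropic with regularity $\gamma\in(1,2)$.
\begin{enumerate}
\item If $D>0$, then $\dim_F\mu\ge D/\gamma$ almost surely.
\item If $d\ge3$, there is $\e_0=\e_0(d,g)>0$ such that for $0<\e<\e_0$, almost surely
$$
\dim_F\mu=\dim_2\mu=\frac{d-4\wp}{1+2\wp}.
$$
\end{enumerate}
\end{theorem}

The number $D$ is the known exponent of the {\it expected} pair correlation \cite{LJ85,BGH}. Part (2) says that it controls all frequencies at once for a single realization of the flow. We do not determine the exact value outside the range of part (2).

\medskip

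Both proofs use Kahane's method of high moments. As in \cite{FS}, the cancellation comes from It\^o's formula, which we apply here to the motion of $2q$ points. This motion degenerates when points cluster, and the loss has to be controlled sharply for Theorem \ref{thmB}. We do this by measuring displacements in a H\"older norm adapted to the configuration. The diffusion matrix then has bounded derivatives of all orders, however the points cluster. This is an instance of the smoothness in Lagrangian coordinates discovered by Ebin and Marsden \cite{EM} for the Euler equation.

\medskip

\noindent{\bf Organization of the paper.} There are four parts.

\smallskip
Part 1 (Sections 2--3) collects the facts about two points and the general tools for Fourier decay.

\smallskip
Part 2 (Section 4) proves Theorem \ref{thmA}.

\smallskip
Part 3 (Sections 5--7) proves Theorem \ref{thmB}. Section 5 reduces the moments to a counting problem, Section 6 solves it under a local energy condition, and Section 7 verifies this condition.

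\smallskip
Part 4 (Section 8) contains remarks and questions.

\medskip

\noindent{\bf Notation.} The constants in $\lesssim$ and $\asymp$ may depend on the flow and on fixed exponents and cutoffs. They never depend on frequencies, scales or positions of points. We put $\varphi_t=\varphi_{0,t}$. Fix a smooth function $\eta$ which equals $1$ on $B(0,1/4)$ and is supported in $B(0,1/2)$. For a finite set $F$, let
$$
\eta_{F,R}(x)=1-\prod_{y\in F}\Big(1-\eta\Big(\frac{x-y}{R}\Big)\Big).
$$
This function equals $1$ within distance $R/4$ of $F$ and vanishes beyond distance $R/2$. Its derivatives of order $l$ are $O(R^{-l})$, with a constant depending on $\#F$.

\section{Preliminaries}

\subsection{Stochastic flows.} In all the cases above, (\ref{flow}) generates a flow of $C^1$ diffeomorphisms with stationary independent increments \cite[Chapter 4]{Ku}. The motion of $n$ points is a diffusion with generator
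$$
L_n=\sum_ib(x_i)\cdot\nabla_i+\frac12\sum_{i,j}C(x_i-x_j):\nabla_i\nabla_j,
$$
and distinct points never meet. The measure $m$ has a bounded density.

For $0\le f\in C_c(\R^d)$, the process $T\mapsto\int f\circ\varphi_{-T,t}\,dm$ is a non-negative martingale. Hence $\varphi_{-T,t}m$ almost surely has a vague limit $\mu_t$, with $\E\mu_t\le m$. Each $\mu_t$ has the law of $\mu=\mu_0$, and for $t>0$,
\begin{equation}\label{markov}
\mu=\varphi_{-t,0}\,\mu_{-t},\qquad\mbox{where $\mu_{-t}$ and $\varphi_{-t,0}$ are independent.}
\end{equation}

\subsection{Two points in a periodic flow.} The next lemma is essentially contained in \cite{BS}.

\begin{lemma}\label{perenergy}
For a periodic flow with $\lambda_{\rm top}>0$, there is $s>0$ such that $\E I_s(\mu|_B)<\infty$ for every ball $B$ of radius $1$.
\end{lemma}

\begin{proof}
Since $Q_k>0$ for $k\ne0$, the Gaussian vector $(U(1,x),\nabla U(1,x))$ is non-degenerate. The induced diffusion on $\T^d\times S^{d-1}$ is therefore elliptic and uniquely ergodic. By the Khasminskii--Carverhill formula \cite{Ca}, $T^{-1}\E\log|\nabla\varphi_T(x)v|$ is the expected time average of a continuous function along this diffusion, whose stationary mean is $\lambda_{\rm top}$. It thus converges to $\lambda_{\rm top}$ uniformly in $x$ and in the unit vector $v$. Fix $T$ such that $\E\log|\nabla\varphi_T(x)v|\ge2$ for all $x,v$.

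Let $\Lambda$ be the bi-Lipschitz constant of $\varphi_T$ on $\T^d$. It has all moments \cite{Ki}. Put $Z=\log\big(\dist(\varphi_Tx,\varphi_Ty)/\dist(x,y)\big)$, so that $|Z|\le\log\Lambda$. By dominated convergence there is $r_0>0$ such that $\E Z\ge1$ when $\dist(x,y)\le r_0$. For such points and for small $s>0$,
$$
\E e^{-sZ}\le1-s+s^2\,\E[\Lambda\log^2\Lambda]\le1-s/2.
$$
Hence, for all $x\ne y$,
$$
\E\dist(\varphi_Tx,\varphi_Ty)^{-s}\le(1-s/2)\dist(x,y)^{-s}+r_0^{-s}\,\E\Lambda^s .
$$
By iteration, the expected $s$-energy of $\varphi_{-nT,0}m$ on $\T^d$ is bounded in $n$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Two points in an isotropic flow.}\label{twopoint} The computation in this subsection is due to Le Jan \cite{LJ85}. The matrix $C$ is smooth away from $0$ and belongs to $C^{2+\alpha}$ for some $\alpha>0$. It decreases rapidly at infinity, together with its derivatives. The difference of two points is a diffusion on $\R^d\setminus\{0\}$ with generator
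$$
{\mathcal L}=S(z):\nabla^2,\qquad S(z)=C(0)-C(z).
$$
Let $P_T$ be its semigroup. Write $r=|z|$. By isotropy $S(z)z=\ell(r)z$, and $\ell(r)\asymp\min(r^2,1)$. The vector field $G=\dv S$ has the form $G(z)=G_0(r)z/r$. By (\ref{spec}), $G$ equals $\e$ times a field which does not depend on $\e$. Define
$$
\psi(z)=\exp\int_{|z|}^\infty\frac{G_0(r)}{\ell(r)}\,dr,\qquad\mbox{so that}
$$
\begin{equation}\label{rev}
S\nabla\psi+G\psi=0,\qquad{\mathcal L}f=\psi^{-1}\dv(\psi S\nabla f).
\end{equation}
With $M=\int|k|^4g(k)\,dk$, Taylor's formula gives
$$
\ell(r)=\frac{M(d-1+3\e)}{2d(d+2)}\,r^2\,(1+O(r^\alpha)),\qquad G_0(r)=\frac{M\e}{d}\,r\,(1+O(r^\alpha)).
$$
Since $2(d+2)\e/(d-1+3\e)=d-D$, we obtain
\begin{equation}\label{psi}
\psi(z)\asymp\min(|z|,1)^{D-d}.
\end{equation}
Moreover, $\psi-1$ decreases rapidly at infinity. These estimates are uniform for $\e\le1$.

By (\ref{rev}), $P_T$ is symmetric with respect to $\psi\,dz$. Since $P_T1=1$, this measure is invariant. Put $\mu^T=\varphi_{-T,0}m$. For $0\le f\in C_c(\R^d)$ and $F(z)=\int f(x)f(x-z)dx$, translation invariance gives
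\begin{equation}\label{second}
\E[\mu^T(f)^2]=\int P_TF\,dz\lesssim\int(P_TF)\,\psi\,dz=\int F\psi\,dz .
\end{equation}
The same computation gives $\E[\mu^T\otimes\mu^T]\lesssim\psi(x-y)\,dx\,dy$. If $D>0$, it follows that $\mu^T(f)$ converges in $L^2$, that $\E\mu=m$, and that
\begin{equation}\label{isoenergy}
\E I_s(\mu|_B)<\infty\qquad\mbox{for all $s<D$ and all balls $B$.}
\end{equation}

\section{Prelude to Fourier decay}

\subsection{Kahane's method.} Multiplication by a test function preserves polynomial Fourier decay. By a partition of unity, it is therefore enough to estimate $\widehat{\chi\mu}$ for one open ball $B$ of radius $1$ and one real $\chi\in C_c^\infty(B)$, with an exponent independent of both. We fix $B$ and $\chi$ from now on. For a finite measure $\nu$ on $B$, let
$$
Y_t(\nu,\xi)=\int\chi(\varphi_tx)\,e^{-i\xi\cdot\varphi_tx}\,d\nu(x).
$$

\begin{lemma}\label{kahane}
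Let $K\ge0$ be a measurable function of $\nu$ with $\E K(\mu|_B)<\infty$. Let $\delta,\kappa>0$ and $q\in\N$. Suppose that for all large dyadic $N$ and $t=N^{-\delta}$,
$$
\E|Y_t(\nu,\xi)|^{2q}\lesssim N^{-d-\kappa q}\qquad\mbox{whenever }N\le|\xi|\le2N\mbox{ and }K(\nu)\le\log^2N.
$$
Then almost surely $\widehat{\chi\mu}(\xi)=O(|\xi|^{-\kappa'/2})$ for every $\kappa'<\kappa$.
\end{lemma}

\begin{proof}
Use (\ref{markov}) with $t=N^{-\delta}$. The contribution of $\mu_{-t}|_{B^c}$ to $\widehat{\chi\mu}(\xi)$ is at most $\int_{B^c}|\chi\circ\varphi_{-t,0}|\,d\mu_{-t}$ for all $\xi$. This has expectation $O(e^{-c/t})$, because the one-point motion has bounded coefficients and $\chi$ is supported at positive distance from $B^c$.

The probabilities of the events $K(\mu_{-t}|_B)>\log^2N$ are summable over dyadic $N$. Outside this event, condition on $\mu_{-t}$ and apply Markov's inequality. The probability that $\mu_{-t}|_B$ contributes more than $N^{-\kappa'/2}$ at some $\xi\in\Z^d$ with $N\le|\xi|\le2N$ is $O(N^{-(\kappa-\kappa')q})$. The Borel--Cantelli lemma now gives the decay on $\Z^d$.

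Finally, let $\chi_1$ be smooth, equal to $1$ on $B$ and supported in the doubled ball $2B$. Expanding in a Fourier series gives
$$
\widehat{\chi\mu}(\xi)=(2\pi)^{-d}\sum_{k\in\Z^d}\widehat{\chi\mu}(k)\,\widehat{\chi_1}(\xi-k),
$$
which extends the decay to $\R^d$.
\end{proof}

To expand the moments, write
$$
\x=(x_1,\dots,x_q,y_1,\dots,y_q),\quad\p=(-\xi,\dots,-\xi,\xi,\dots,\xi),\quad\sigma_\x=\sum_{j=1}^q(\delta_{x_j}-\delta_{y_j}).
$$
If $X_t$ is the motion of $2q$ points started from $\x$, then
\begin{equation}\label{expand}
\E|Y_t(\nu,\xi)|^{2q}=\int\Theta_t(\x,\xi)\,d\nu^{2q}(\x),\qquad\Theta_t(\x,\xi)=\E\big[\chi^{\otimes2q}(X_t)\,e^{i\p\cdot X_t}\big].
\end{equation}
The diffusion matrix $a$ of $X$ satisfies
\begin{equation}\label{symbol}
\p\cdot a(\x)\p=\int|\widehat{\sigma_\x}(k)|^2\ \xi\cdot Q(dk)\,\xi .
\end{equation}

\subsection{Stochastic calculus.} The next lemma is a parametrix estimate. It needs ellipticity only at the starting point, and only in the direction of the frequency.

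\begin{lemma}\label{osc}
Let $X$ be a diffusion in $\R^n$ with generator $L=b\cdot\nabla+\frac12a:\nabla^2$ and $X_0=x_0$. Let $|f|\le M_0$ on $\R^n$. Suppose that $a$, $b$ and $f$ are smooth on the closed unit ball about $x_0$, with derivatives of order $k$ bounded there by $M_k$. Let $|\theta|\le M_0$, $\lambda\ge1$ and $t=\lambda^{-7/4}$. If $\theta\cdot a(x_0)\theta\ge\lambda^{-1/8}$, then for every $A>0$,
$$
\big|\E[f(X_t)e^{i\lambda\theta\cdot X_t}]\big|\le C\lambda^{-A},
$$
where $C$ depends only on $n$, $A$ and $(M_k)$.
\end{lemma}

\begin{proof}
Put $\Gamma(x)=\frac12\theta\cdot a(x)\theta\ge0$. For a smooth function $u$,
$$
L(e^{i\lambda\theta\cdot x}u)=e^{i\lambda\theta\cdot x}({\mathcal R}-\lambda^2\Gamma)u,\qquad{\mathcal R}=L+i\lambda(a\theta)\cdot\nabla+i\lambda\,b\cdot\theta.
$$
For $0\le s\le t$, let ${\mathcal R}_s=e^{s\lambda^2\Gamma}{\mathcal R}e^{-s\lambda^2\Gamma}$. It is obtained from ${\mathcal R}$ by replacing $\nabla$ with $\nabla-s\lambda^2\nabla\Gamma$. Since $s\lambda^2\le\lambda^{1/4}$, its coefficients and all their $x$-derivatives are $O(\lambda^{5/4})$ on the ball. Define
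$$
f_0(s)=f,\qquad f_{k+1}(s)=\int_0^s{\mathcal R}_rf_k(r)\,dr .
$$
As $t\lambda^{5/4}=\lambda^{-1/2}$, the function $f_k$ and all its $x$-derivatives are $O(\lambda^{-k/2})$. The function
$$
u(s,x)=e^{i\lambda\theta\cdot x-s\lambda^2\Gamma(x)}\sum_{k=0}^Jf_k(s,x)
$$
is thus bounded on the ball and satisfies
$$
|(L-\partial_s)u|=e^{-s\lambda^2\Gamma}|{\mathcal R}_sf_J|\lesssim\lambda^{5/4-J/2}.
$$
Let $\tau$ be the exit time from the ball. It\^o's formula for $u(t-s,X_s)$, stopped at $t\wedge\tau$, gives
$$
\big|\E[f(X_t)e^{i\lambda\theta\cdot X_t}]\big|\lesssim|u(t,x_0)|+\lambda^{-J/2}+{\mathbb P}(\tau\le t).
$$
The first term is $O(\exp(-\lambda^{1/8}/2))$ and the last is $O(e^{-c/t})$. Take $J\ge2A$.
\end{proof}

\section{Fourier decay for smooth flows}

By (\ref{symbol}) and Lemma \ref{osc}, only configurations with small $\widehat{\sigma_\x}$ contribute to (\ref{expand}). We show that they are very rare when $q$ is large.

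\begin{lemma}\label{vino}
For all $s,A>0$ there are $l,q\in\N$ with the following property. If $\nu$ is a measure on $B$ with $\nu(B(x,r))\le r^s$ for all $x$ and $r$, then for $0<h<1$,
$$
\nu^{2q}\{\x:\ |\widehat{\sigma_\x}(k)|\le h\ \mbox{for all }k\in\Z^d,\ |k|_\infty\le l\}\lesssim h^A .
$$
\end{lemma}

\begin{proof}
Take $l\ge4A/s$ and $q\ge l+4lA/s$, and put $r=h^{1/(4l)}$. Suppose first that no $l$ of the points $x_1,\dots,x_q$ are pairwise $r$-separated. Then all of them lie within $r$ of a subset with fewer than $l$ elements. Such configurations have measure $O(r^{s(q-l)})=O(h^A)$.

Otherwise we may assume that $x_1,\dots,x_l$ are $r$-separated. Fix the other variables. If the corresponding section of our set is not empty, fix a point $(x_1,\dots,x_l)$ of it, and consider the trigonometric polynomial
$$
P(z)=\prod_{j=1}^l\omega(z-x_j),\qquad\omega(z)=\sum_{i=1}^d(1-\cos z_i).
$$
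It is non-negative and vanishes at $x_1,\dots,x_l$. Its coefficients are bounded and its frequencies satisfy $|k|_\infty\le l$. For any other point $(x_1',\dots,x_l')$ of the section, the Fourier transform of $\sum_j(\delta_{x_j'}-\delta_{x_j})$ has modulus at most $2h$ at these frequencies. Hence $\sum_jP(x_j')\lesssim h$. On the other hand, by separation, for $z\in B$,
$$
P(z)\gtrsim\dist(z,\{x_1,\dots,x_l\})^2\,r^{2l}.
$$
So every $x_j'$ lies within $O(h^{1/4})$ of $\{x_1,\dots,x_l\}$, and the section has measure $O(h^{sl/4})=O(h^A)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmA}.} By Lemma \ref{perenergy} or (\ref{isoenergy}), there is $s>0$ such that $K(\nu)=I_{2s}(\nu)$ satisfies $\E K(\mu|_B)<\infty$. If $K(\nu)\le\log^2N$, then $\nu(B(x,r))\lesssim r^s\log N$. Choose $l,q$ from Lemma \ref{vino} with $A=8(d+2)^2$.

Let $N\le|\xi|\le2N$ and $t=N^{-7/4}$. We apply Lemma \ref{osc} with $\lambda=N$ and $\theta=\p/N$. It shows that $\Theta_t(\x,\xi)=O(N^{-d-2})$ unless
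\begin{equation}\label{bad}
N^{-2}\int|\widehat{\sigma_\x}(k)|^2\ \xi\cdot Q(dk)\,\xi<N^{-1/8}.
\end{equation}
Let $k\in\Z^d$ with $0<|k|_\infty\le l$. The left side of (\ref{bad}) is $\gtrsim|\widehat{\sigma_\x}(k)|^{d+2}$. In the periodic case this holds because $Q_k>0$. In the isotropic case it holds because the density of $Q$ is positive definite near $k$, and $|\widehat{\sigma_\x}|$ is bounded and Lipschitz with constant $2q$.

Since also $\widehat{\sigma_\x}(0)=0$, Lemma \ref{vino} applies with $h\asymp N^{-1/(8d+16)}$. Thus (\ref{expand}) gives
$$
\E|Y_t(\nu,\xi)|^{2q}\lesssim N^{-d-2}(\log N)^{2q}\lesssim N^{-d-1}.
$$
By Lemma \ref{kahane}, $\dim_F\mu\ge1/q$ almost surely. \qquad$\Box$

\section{Flows of finite regularity}

In Sections 5--7 the flow is isotropic with regularity $\gamma\in(1,2)$. For $1<\beta<\gamma$, let
$$
\|f\|_\beta=\|f\|_\infty+\|\nabla f\|_\infty+\sup_{x\ne y}\frac{|\nabla f(x)-\nabla f(y)|}{|x-y|^{\beta-1}},\qquad\Delta(\x)=\sup_{\|f\|_\beta\le1}|\sigma_\x(f)|.
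$$
The goal of this section is the following estimate.

\begin{proposition}\label{key}
Let $0<\delta<1$, $\gamma-\beta<\delta/20$, $q\in\N$ and $A>0$. Let $N\le|\xi|\le2N$ and $t=N^{-\delta}$. If $\x\in B^{2q}$ consists of distinct points and $\Delta(\x)\ge N^{-1+\delta}$, then
$$
|\Theta_t(\x,\xi)|\lesssim N^{-A}.
$$
\end{proposition}

In this section we list the points as $\x=(z_1,\dots,z_{2q})$. We measure a displacement $\h=(h_1,\dots,h_{2q})$ by the norm
$$
\|\h\|_\x=\inf\{\|v\|_\beta:\ v:\R^d\to\R^d,\ v(z_i)=h_i\mbox{ for all }i\}.
$$
The dual norm of a vector ${\mathbf u}=(u_i)$ is $\|{\mathbf u}\|_\x^*=\sup_{\|v\|_\beta\le1}|\sum_iu_i\cdot v(z_i)|$. In particular,
\begin{equation}\label{dual}
\|\p\|_\x^*\asymp|\xi|\,\Delta(\x).
\end{equation}

\subsection{Smoothness.} The covariance $C$ is not smooth at the origin. Nevertheless, we have the following.

\begin{lemma}\label{smooth}
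For every $n\ge0$ and every $\h$ with $\|\h\|_\x\le1/4$,
$$
\big|{\mathbf u}\cdot\nabla^na(\x+\h)[\h^1,\dots,\h^n]\,{\mathbf u}'\big|\lesssim_n\|{\mathbf u}\|_\x^*\,\|{\mathbf u}'\|_\x^*\prod_{l=1}^n\|\h^l\|_\x .
$$
\end{lemma}

\begin{proof}
The density of $Q$ is a symbol of order $-d-2\gamma$. A dyadic partition of unity in $k$ therefore gives
$$
C(z)=\sum_{j\ge0}2^{-2\gamma j}C_j(2^jz),
$$
where the $C_j$ form a bounded subset of the Schwartz space.

Assume that $\|\h^l\|_\x\le1$. Choose extensions $v,v_1,\dots,v_n$ of $\h,\h^1,\dots,\h^n$ with $\|v\|_\beta\le1/2$ and $\|v_l\|_\beta\le2$. Put $\Phi(z)=z+v(z)$ and $V=(\Phi,v_1,\dots,v_n)$. The $j$-th term of the series contributes
\begin{equation}\label{jterm}
2^{-2\gamma j}\sum_{i,i'}u_i\cdot H_j\big(2^j(V(z_i)-V(z_{i'}))\big)u'_{i'},
\end{equation}
where $H_j(w_0,\dots,w_n)=\nabla^nC_j(w_0)[w_1,\dots,w_n]$.

We have $|v_l(z)-v_l(z')|\le4|\Phi(z)-\Phi(z')|$. So (\ref{jterm}) is unchanged if we multiply $H_j$ by $\prod_{l\ge1}\eta\big(w_l/(16\sqrt{1+|w_0|^2})\big)$. After this change the $H_j$ are bounded in the Schwartz space of $\R^{d(n+1)}$. By Fourier inversion, (\ref{jterm}) is at most a constant times
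$$
2^{-2\gamma j}\int|\widehat{H_j}(\zeta)|\ \Big|\sum_iu_i\,e^{i2^j\zeta\cdot V(z_i)}\Big|\ \Big|\sum_iu_i'\,e^{-i2^j\zeta\cdot V(z_i)}\Big|\,d\zeta .
$$
Since $\nabla V$ is bounded and $(\beta-1)$-H\"older, $\|e^{i\zeta\cdot V}\|_\beta\lesssim(1+|\zeta|)^\beta$. Hence (\ref{jterm}) is $O(2^{-2(\gamma-\beta)j}\|{\mathbf u}\|^*_\x\|{\mathbf u}'\|^*_\x)$, which is summable in $j$.
\end{proof}

\subsection{Ellipticity.}

\begin{lemma}\label{ell}
If $\|\h\|_\x\le1/4$, then $\p\cdot a(\x+\h)\p\gtrsim|\xi|^2\Delta(\x)^{2\gamma/\beta}$.
\end{lemma}

\begin{proof}
Take $\Phi$ as in the last proof. Composition with $\Phi^{-1}$ is bounded for $\|\cdot\|_\beta$, so $\Delta(\x)\lesssim\Delta(\x+\h)$. Let $\sigma=\sigma_{\x+\h}$, let $F\subset2B$ be its support, and let $H$ be its norm in the Sobolev space $H^{-\gamma-d/2}$. Note that $H\lesssim1$.

Since $\sigma$ is supported in $2B$, we have $|\widehat\sigma(k)|\lesssim H$ for $|k|\le1$. Thus a sufficiently small fixed ball about $k=0$ accounts for at most half of $H^2$. Outside this ball the density of $Q$ is $\gtrsim(1+|k|)^{-d-2\gamma}I$. By (\ref{symbol}),
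$$
\p\cdot a(\x+\h)\p\gtrsim|\xi|^2H^2.
$$

It remains to show that $|\sigma(f)|\lesssim H^{\beta/\gamma}$ when $\|f\|_\beta\le1$. Take a Littlewood--Paley decomposition $f=\sum_{j\ge0}f_j$, with $\|\nabla^lf_j\|_\infty\lesssim_l2^{j(l-\beta)}$. The function $f_j\eta_{F,2^{-j}}$ agrees with $f_j$ on $F$, obeys the same derivative bounds, and is supported on a set of volume $O(2^{-jd})$. By interpolation between Sobolev spaces of integer order, its norm in $H^{\gamma+d/2}$ is $O(2^{j(\gamma-\beta)})$. Therefore
$$
|\sigma(f)|\lesssim\sum_{j\ge0}\min\big(2^{j(\gamma-\beta)}H,\ 2^{-j\beta}\big)\lesssim H^{\beta/\gamma}.\qedhere
$$
\end{proof}

\noindent{\it Proof of Proposition \ref{key}.} By John's ellipsoid theorem, there is a linear map $T$ of $\R^{2qd}$ such that $c|w|\le\|Tw\|_\x\le|w|/8$, where $c>0$ depends only on $qd$. Write $X_s=\x+TW_s$. Then $W$ is a diffusion without drift, started at $0$. By Lemma \ref{smooth}, its diffusion matrix $\tilde a$ has bounded derivatives of all orders on $\{|w|\le2\}$, uniformly in $\x$. The same is true of $\chi^{\otimes2q}(\x+Tw)$, because $\max_i|h_i|\le\|\h\|_\x$.

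Write $\p\cdot Tw=\lambda\theta\cdot w$ with $|\theta|=1$. By (\ref{dual}), $\lambda\asymp N\Delta(\x)\ge N^\delta$. By Lemma \ref{ell}, for $|w|\le2$,
$$
\theta\cdot\tilde a(w)\theta=\lambda^{-2}\,\p\cdot a(\x+Tw)\p\gtrsim\Delta(\x)^{2(\gamma-\beta)/\beta}\ge N^{-\delta/10}.
$$
For large $N$, the left side therefore exceeds $\lambda^{-1/8}$, and $\lambda^{-7/4}\le t$. At time $t-\lambda^{-7/4}$ the process $W$ is in the unit ball, except with probability $O(e^{-c/t})$. We apply the Markov property at this time and then Lemma \ref{osc}, with $A/\delta$ in place of $A$. This gives $|\Theta_t(\x,\xi)|\lesssim e^{-cN^\delta}+\lambda^{-A/\delta}\lesssim N^{-A}$. \qquad$\Box$

\section{Counting the remaining configurations}

We now estimate the measure of the set where $\Delta$ is small. For a dyadic cube $J$ of side $R\le1$ and a dyadic number $\rho\le R$, let
$$
Z_\nu(J,\rho)=\sum_{I\subset J}\nu(I)^2,
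$$
where $I$ runs over the dyadic cubes of side $\rho$. For $s>0$, put $u=(\gamma-1)s$ and
$$
K_s(\nu)=\sup_{J,\rho}\ R^{-u}\rho^{-s}Z_\nu(J,\rho).
$$
Finiteness of $K_s(\nu)$ prevents the close pairs of points from concentrating in a small region.

\begin{proposition}\label{count}
Let $\nu$ be a measure on $B$, and let $s>0$, $1<\beta<\gamma$ and $q\in\N$. For all small $h>0$,
\begin{enumerate}
\item $\nu^{2q}\{\Delta\le h\}\lesssim I_s(\nu)^q\,h^{qs/\beta}$,
\item $\nu^{2q}\{\Delta\le h\}\lesssim K_s(\nu)^q\,h^{qs}\log^q(1/h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=h^{1/\beta}$ and suppose that $\Delta(\x)\le h$.

\medskip
\noindent(1). Join two points of $\x$ if their distance is less than $Mr$, where $M$ is a large constant. For a connected component $F$, the integer $\sigma_\x(F)=\sigma_\x(\eta_{F,Mr})$ is $O(h(Mr)^{-\beta})=O(M^{-\beta})$, so it is zero. After permuting the $y_j$, we may therefore assume that
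\begin{equation}\label{pair}
|x_j-y_j|\lesssim r\qquad(1\le j\le q).
\end{equation}
Each pair then ranges over a set of measure $O(I_s(\nu)r^s)$, which proves (1).

\medskip
\noindent(2). We may assume that $K_s(\nu)=1$. We first claim that for all $z,w\in\R^d$ and all $R,\rho>0$,
\begin{equation}\label{window}
\nu\otimes\nu\{(x,y):\ |x-z|\le R,\ |x-y-w|\le\rho\}\lesssim R^u\rho^s .
\end{equation}
It suffices to treat dyadic $R,\rho\le1$. If $\rho\le R$, both $x$ and $y$ lie in boundedly many cubes of side $R$. The $\rho$-cube containing either point determines that of the other up to boundedly many choices. The claim then follows from the Cauchy--Schwarz inequality. If $\rho>R$, the left side is at most
$$
\nu(B(z,R))\,\nu(B(z-w,2\rho))\lesssim(R\rho)^{(u+s)/2}\le R^u\rho^s,
$$
because $u\le s$.

Next we attach a binary tree to $\x$. Start with the singletons of $\{1,\dots,q\}$, and repeatedly merge the two groups whose sets of points $x_j$ are closest. For a group $T$, put
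$$
e(T)=\sum_{j\in T}(x_j-y_j),\qquad x_T=x_{\min T}.
$$
Suppose that $T_1$ and $T_2$ are merged at distance $R_0$, with $\min T_1<\min T_2$. Label this merger by a dyadic number $R\asymp\max(R_0,r)$. We claim that
\begin{equation}\label{merge}
|x_{T_1}-x_{T_2}|\lesssim R,\qquad|e(T_1)|\lesssim hR^{1-\beta}.
\end{equation}
The merging distances do not decrease, so the merged group has diameter at most $qR_0$. This gives the first bound. If $R_0$ is at most a large constant times $r$, the second follows from (\ref{pair}) and $r=hr^{1-\beta}$. Otherwise, let $F=\{x_j:j\in T_1\}$. Every other $x_j$ is at distance at least $R_0$ from $F$. By (\ref{pair}), the vector-valued function $f(x)=(x-x_{T_1})\eta_{F,R_0}(x)$ satisfies $\sigma_\x(f)=e(T_1)$. Since $\|f\|_\beta\lesssim R^{1-\beta}$, (\ref{merge}) follows. Testing against a function which is linear on $B$ also gives
\begin{equation}\label{root}
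|e(\{1,\dots,q\})|\lesssim h .
\end{equation}

There are $O(\log^q(1/h))$ labelled trees. Fix one, and let $T$ be one of its groups. Let $E_T(z,R',w,\rho)$ be the set of $(x_j,y_j)_{j\in T}$ which satisfy (\ref{merge}) at all mergers that build $T$, together with
$$
|x_T-z|\le R',\qquad|e(T)-w|\le\rho .
$$
We prove by induction that, for all $z,w,R',\rho$,
\begin{equation}\label{ind}
\nu^{2\#T}\big(E_T(z,R',w,\rho)\big)\lesssim(R')^u\rho^s\,h^{s(\#T-1)} .
\end{equation}
For a singleton this is (\ref{window}). Let $T=T_1\cup T_2$ with label $R$, so that $x_T=x_{T_1}$. The variables of $T_1$ lie in $E_{T_1}(z,R',0,ChR^{1-\beta})$. When they are fixed, the variables of $T_2$ lie in $E_{T_2}(x_{T_1},CR,w-e(T_1),\rho)$. By Fubini's theorem, the measure in (\ref{ind}) is at most a constant times
$$
(R')^u(hR^{1-\beta})^s\cdot R^u\rho^s\cdot h^{s(\#T-2)}=(R')^u\rho^s\,h^{s(\#T-1)}R^{(\gamma-\beta)s}.
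$$
Since $R\lesssim1$, this proves (\ref{ind}). We apply it to the whole tree with $R'=1$, $w=0$ and $\rho\asymp h$, as (\ref{root}) permits. This gives (2).
\end{proof}

\section{Correlation functions and Proof of Theorem \ref{thmB}}

It remains to bound $K_s(\mu|_B)$. For this we need the correlation function of $n$ pairs, with the exact singularity inside each pair. We use the notation of Subsection \ref{twopoint}. Divide $\{1,\dots,2n\}$ into the pairs $\{2l-1,2l\}$, and write $i\not\sim j$ if $i$ and $j$ belong to different pairs. Put $x_{ij}=x_i-x_j$ and
$$
\Psi(x_1,\dots,x_{2n})=\prod_{l=1}^n\psi(x_{2l-1}-x_{2l}).
$$

\begin{proposition}\label{corr}
Let $d\ge3$ and $n\ge2$. If $\e$ is small enough in terms of $d$, $g$ and $n$, then $\E[\mu\otimes\mu]=\psi(x-y)\,dx\,dy$ and
$$
\E[\mu^{\otimes2n}]\lesssim\Psi\cdot\Big(1+\sum_{i\not\sim j}|x_{ij}|^{-1}\Big)\,dx_1\cdots dx_{2n}.
$$
\end{proposition}

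\begin{proof}
We assume that $\e\le1$ and $D\ge d-1$. The constants in this proof do not depend on $\e$. Define radial functions on $\R^d\setminus\{0\}$ by
$$
v(r)=r^{-1}(1+r)^{-d},\qquad w(r)=\int_r^\infty\frac{1}{\rho^{d-1}\psi(\rho)\ell(\rho)}\int_0^\rho\tau^{d-1}\psi(\tau)v(\tau)\,d\tau\,d\rho .
$$
By (\ref{psi}), $|w'(r)|\lesssim r^{-2}$ for $r\le1$ and $|w'(r)|\lesssim r^{1-d}$ for $r\ge1$. Since $d\ge3$, the integral converges and $0<w\lesssim r^{-1}$. By (\ref{rev}), ${\mathcal L}w=-v$.

\medskip
\noindent{\it Two points.} It\^o's formula gives $\int_0^\infty P_Tv\,dT\le w$. The function $F$ in (\ref{second}) is $O(v)$, and $w|\psi-1|$ is integrable. Hence $\int(P_TF)|\psi-1|\,dz\to0$ along a sequence $T\to\infty$. Since $\psi\,dz$ is invariant and $\mu^T(f)$ converges in $L^2$, we get $\E[\mu(f)^2]=\int F\psi\,dz$. The first assertion follows by polarization.

\medskip
\noindent{\it The adjoint operator.} Let $\zeta=\nabla\log\psi$ and $\zeta_i=\nabla_i\log\Psi$. Then $S\zeta+G=0$ and $|\zeta(z)|\lesssim\e/|z|$. If $P=\{i,i'\}$ is a pair, then $\zeta_i=-\zeta_{i'}=\zeta(x_{ii'})$. Define the vector fields
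$$
F_P(y)=G(y-x_i)+G(y-x_{i'})+\big(C(y-x_i)-C(y-x_{i'})\big)\zeta(x_{ii'}),\qquad{\mathcal F}=\sum_PF_P .
$$
The identity $S\zeta+G=0$ gives
\begin{equation}\label{vanish}
F_P(x_i)=F_P(x_{i'})=0 .
\end{equation}
Put $\varrho(z)=(1+|z|)^{-d-1}$. Using the mean value theorem when $|x_{ii'}|\le1$, we obtain
\begin{equation}\label{Fbound}
|F_P(y)|+|\nabla F_P(y)|\lesssim\e\big(\varrho(y-x_i)+\varrho(y-x_{i'})\big).
\end{equation}

By (\ref{rev}), the part of $L_{2n}$ which acts inside one pair is symmetric with respect to $\Psi\,dx$. The rest of $L_{2n}$ is $\frac12\sum_{i\not\sim j}C(x_{ij}):\nabla_i\nabla_j$. Its contribution to $\Psi^{-1}L_{2n}^*(\Psi f)$ is
$$
\frac12\sum_{i\not\sim j}(\nabla_i+\zeta_i)(\nabla_j+\zeta_j):\big(C(x_{ij})f\big).
$$
Expanding this and using (\ref{vanish}), we find that, at distinct points,
\begin{equation}\label{adjoint}
\Psi^{-1}L_{2n}^*(\Psi f)=L_{2n}f+\sum_i{\mathcal F}(x_i)\cdot\nabla_if+{\mathcal V}f,
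\end{equation}
where
$$
{\mathcal V}=\frac12\sum_i\sum_{P\not\ni i}\big(\dv F_P(x_i)+\zeta_i\cdot F_P(x_i)\big).
$$

\medskip
\noindent{\it A supersolution.} Let
$$
W=1+\sum_{i\not\sim j}w(x_{ij}),\qquad\Sigma=\sum_{i\not\sim j}v(x_{ij}).
$$
Then $L_{2n}W=-\Sigma$ and $W\lesssim1+\Sigma$. We estimate the other two terms of (\ref{adjoint}) for $f=W$.

The drift term is $\sum_{i\not\sim j}\nabla w(x_{ij})\cdot({\mathcal F}(x_i)-{\mathcal F}(x_j))$. By (\ref{Fbound}), ${\mathcal F}$ has Lipschitz constant $O(\e)$. So a term with $|x_{ij}|\le1$ is $O(\e|x_{ij}|^{-1})=O(\e\Sigma)$. By (\ref{vanish}) and (\ref{Fbound}), $|{\mathcal F}(x_i)|\lesssim\e\Sigma$ for every $i$. So a term with $|x_{ij}|>1$ is also $O(\e\Sigma)$.

In ${\mathcal V}$, the two indices of a pair $\{i,i'\}$ together give $\zeta(x_{ii'})\cdot(F_P(x_i)-F_P(x_{i'}))$. Another use of the mean value theorem and (\ref{Fbound}) yields
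$$
|{\mathcal V}|\lesssim\e\sum_{i\not\sim j}\varrho(x_{ij})\lesssim\e\min(1,\Sigma).
$$
Thus $|{\mathcal V}|W\lesssim\e\Sigma$. Altogether, for small $\e$,
$$
L_{2n}^*(\Psi W)\le-(1-O(\e))\,\Psi\Sigma\le0 .
$$

Let $\Omega$ be the set of configurations of distinct points. On $\Omega$ the operator $L_{2n}$ is locally uniformly elliptic with smooth coefficients. Let $P_T^O$ be its semigroup with killing on leaving a smooth domain $O\Subset\Omega$. The parabolic maximum principle gives $(P_T^O)^*(\Psi W)\le\Psi W$. The motion never leaves $\Omega$, and $\Psi W\gtrsim1$. Letting $O$ increase to $\Omega$, we get for $f\ge0$
$$
\E\int f\,d(\mu^T)^{\otimes2n}=\lim_O\int P_T^Of\,dx\lesssim\lim_O\int(P_T^Of)\,\Psi W\,dx\le\int f\,\Psi W\,dx .
$$
Let $T\to\infty$ and apply Fatou's lemma to continuous $f$ of compact support.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmB}.} Fix $0<s<D$ and $0<\delta<1$, and take $\beta\in(1,\gamma)$ with $\gamma-\beta<\delta/20$. Let $t=N^{-\delta}$ and $N\le|\xi|\le2N$. By (\ref{expand}) and Proposition \ref{key}, every non-atomic measure $\nu$ on $B$ satisfies
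\begin{equation}\label{final}
\E|Y_t(\nu,\xi)|^{2q}\lesssim\nu^{2q}\{\Delta\le N^{-1+\delta}\}+\nu(B)^{2q}N^{-dq}.
\end{equation}
Each of $I_s(\nu)$ and $K_s(\nu)$ dominates $\nu(B)^2$ up to a constant, and finiteness of either excludes atoms.

\medskip
\noindent(1). Take $K=I_s$, which is integrable by (\ref{isoenergy}). If $K(\nu)\le\log^2N$, Proposition \ref{count}(1) bounds (\ref{final}) by a constant times $N^{-(1-\delta)qs/\beta}(\log N)^{2q}$. For every $\kappa<(1-\delta)s/\beta$, Lemma \ref{kahane} therefore applies when $q$ is large. Letting $\delta\to0$ and $s\to D$ gives $\dim_F\mu\ge D/\gamma$.

\medskip
\noindent(2). Fix $n\ge2$ with $n(2-\gamma)d>d+1$, and let $\e$ be small enough for Proposition \ref{corr}. Let $J$ have side $R\le1$ and let $\rho\le R$. To estimate $\E Z_\mu(J,\rho)^n$, integrate first over one point of each pair, keeping the differences inside the pairs fixed. This gives $O(R^{nd-1})$. By (\ref{psi}), each difference then contributes $O(\rho^D)$. Hence
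\begin{equation}\label{Zmoment}
\E\,Z_\mu(J,\rho)^n\lesssim R^{nd-1}\rho^{nD}.
\end{equation}
There are $O(R^{-d})$ cubes of side $R$ which meet $B$, and $u\le(\gamma-1)d$. Summing over dyadic $\rho\le R\le1$,
$$
\E K_s(\mu|_B)^n\lesssim\sum_{R,\rho}R^{n(2-\gamma)d-d-1}\rho^{n(D-s)}<\infty .
$$
We repeat the argument of (1) with $K=K_s$ and Proposition \ref{count}(2). Now (\ref{final}) is $O(N^{-(1-\delta)qs}(\log N)^{3q})$, and we conclude that $\dim_F\mu\ge D$ almost surely.

For the upper bound, let $J=[0,1)^d$. Proposition \ref{corr} and (\ref{psi}) give $\E Z_\mu(J,\rho)\gtrsim\rho^D$, while (\ref{Zmoment}) gives $\E Z_\mu(J,\rho)^2\lesssim\rho^{2D}$. By the Paley--Zygmund inequality, there is $c>0$ such that
$$
{\mathbb P}\big(Z_\mu(J,\rho)\ge c\rho^D\big)\ge c\qquad\mbox{for all dyadic }\rho\le1.
$$
With probability at least $c$, this event occurs for infinitely many $\rho$. Since $I_{s'}(\mu|_J)\gtrsim\rho^{-s'}Z_\mu(J,\rho)$, we then have $I_{s'}(\mu|_J)=\infty$ for all $s'>D$, so $\dim_2\mu\le D$.

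The event $\{\dim_2\mu\le D\}$ is invariant under spatial translations of $U$. These act ergodically, because $U$ is Gaussian and $C$ vanishes at infinity. The event thus has probability one, and almost surely $D\le\dim_F\mu\le\dim_2\mu\le D$. \qquad$\Box$

\section{Remarks and open questions}

(1). The exponent in Theorem \ref{thmA} is very small. It depends only on $d$ and on the energy exponent of the equilibrium, and it uses only the modes $|k|_\infty\le l$ of the noise. The constant in the decay estimate does depend on the strength of the noise. Our results therefore say nothing about the SRB measure of the unperturbed vector field $b$, and the general deterministic problem remains open.

\bigskip

(2). The assumptions that $d\ge3$ and that $\e$ is small are used only in Proposition \ref{corr}. There they ensure that the expected pair correlation is not dominated by rare events. Without them, the almost sure correlation dimension may be larger than $D$.

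\medskip
{\bf (Qu 1).} For isotropic flows of regularity $\gamma\in(1,2)$, for which $d$ and $\wp$ do we have $\dim_F\mu=\dim_2\mu$?

\bigskip

(3). Proposition \ref{count} needs the local exponent $u=(\gamma-1)s$, and $u$ cannot exceed $d$ when $s$ approaches $D$. For weak compressibility, our method therefore stops at about two derivatives.

\medskip
{\bf (Qu 2).} What is the Fourier dimension of the statistical equilibrium of a smooth isotropic flow? Does it tend to $d$ as $\wp\to0$?

\end{document}
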